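\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist{nolistsep}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newenvironment{subproof}[1][Proof]{\begin{proof}[#1]}{\end{proof}}

\newcommand{\PP}{\mathbb P}
\newcommand{\via}[1]{\xrightarrow{#1}}
\newcommand{\KK}{\overleftrightarrow{K}}
\newcommand{\last}{\mathrm{end}}

\title{Subdivisions in digraphs of polylogarithmic out-degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In 1985, Thomassen constructed $n$-vertex digraphs of minimum out-degree $\Omega(\log n)$ with no subdivision of the complete digraph on three vertices. In the other direction, K\"uhn, Osthus, and Young proved that minimum out-degree of order $n^{3/4}$ forces a subdivision of any fixed complete digraph. We close this gap up to the power of the logarithm: every $n$-vertex digraph with minimum out-degree at least $Ct^2(\log n)^5$ contains a subdivision of the complete digraph on $t$ vertices. The quadratic dependence on $t$ is best possible. In particular, Mader's conjecture on subdivisions of transitive tournaments holds up to a polylogarithmic factor.

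The proof develops an idea of Frederickson and Yepremyan, which turns the concentration of walks in a digraph into robust connections between pairs of vertices.
\end{abstract}

\section{Introduction}
\subsection{Subdivisions and minimum out-degree}

A \emph{subdivision} of a digraph $H$ is obtained by replacing the edges of $H$ with internally vertex-disjoint directed paths between the same ordered pairs of vertices. The original vertices are called \emph{branch vertices}. We are interested in how large the minimum out-degree of an $n$-vertex digraph must be in order to force a subdivision of $\KK_t$, the digraph on $t$ vertices with all $t(t-1)$ possible edges.

For undirected graphs, the answer does not depend on $n$. Mader~\cite{mader67} showed that large minimum degree forces a subdivision of $K_t$, and the optimal bound $\Theta(t^2)$ is due to Bollob\'as and Thomason~\cite{BT} and to Koml\'os and Szemer\'edi~\cite{KS}. The directed problem behaves differently.

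\begin{theorem}[Thomassen~\cite{thomassen}]\label{thm:thomassen}
For every $n$, there is an $n$-vertex digraph with minimum out-degree at least $\lfloor \frac12 \log_2 n \rfloor$ and no directed cycle of even length.
\end{theorem}

Every subdivision of $\KK_3$ contains an even directed cycle, because the three subdivided $2$-cycles have the same total length as the two subdivided triangles. Hence no constant out-degree forces a subdivision of $\KK_3$; see also~\cite{DMMS}. Mader proposed that a constant should suffice for acyclic digraphs.

\begin{conjecture}[Mader~\cite{mader85}]\label{conj:mader}
For every $t$, there exists $d$ such that every digraph with minimum out-degree at least $d$ contains a subdivision of the transitive tournament on $t$ vertices.
\end{conjecture}

Mader~\cite{mader96} proved the case $t=4$, and as far as we know the case $t=5$ is open. There are positive results for other patterns~\cite{ACHLMT,GSS}, for immersions~\cite{lochet}, and for host digraphs that are tournaments~\cite{GPS}. For general hosts, K\"uhn, Osthus, and Young studied what can be guaranteed when the out-degree is allowed to grow with $n$. Write $s(n,d)$ for the largest $t$ such that every $n$-vertex digraph with minimum out-degree at least $d$ contains a subdivision of $\KK_t$.

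\begin{theorem}[K\"uhn, Osthus, Young~\cite{KOY}]\label{thm:koy}
We have $s(n,d) \geq \lfloor d^2/(8n^{3/2}) \rfloor$.
\end{theorem}

This has the right order of magnitude when $d$ is linear in $n$, but it gives nothing when $d \leq n^{3/4}$. Theorems~\ref{thm:thomassen} and~\ref{thm:koy} thus leave the out-degree needed for a fixed complete digraph anywhere between $\log n$ and $n^{3/4}$. We know of no better upper bound for general $t$, even for transitive tournaments. Our main result shows that the truth is polylogarithmic.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $H$ be a digraph, and let $h \geq v(H)+e(H)$ be a positive integer. Then every digraph on $n \geq 2$ vertices with minimum out-degree at least $Ch(\log n)^5$ contains a subdivision of $H$.
\end{theorem}

This determines $s(n,d)$ up to a polylogarithmic factor for all $d \leq n/2$.

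\begin{cor}\label{cor:s}
There is an absolute constant $c>0$ such that, whenever $1 \leq d \leq n/2$,
\[\left\lfloor \frac{c\sqrt d}{(\log n)^{5/2}} \right\rfloor \leq s(n,d) \leq 2\sqrt d+2.\]
\end{cor}

The upper bound comes from the usual bipartite example, as in~\cite{KOY}. By Theorem~\ref{thm:thomassen}, the logarithmic factor in the lower bound cannot be removed altogether.

\medskip
\noindent
\textbf{Remark.} For each fixed $t \geq 3$, the least out-degree forcing a subdivision of $\KK_t$ is therefore $(\log n)^{\Theta(1)}$. We do not determine the exponent, which lies between $1$ and $5$. Nor do we prove Conjecture~\ref{conj:mader}, which asks for a bound independent of $n$.

\subsection{Linking through a random set}

Theorem~\ref{thm:main} will follow from a stronger statement, which says that there are many vertices that stay connected to one another when almost all of the digraph is deleted at random. For a finite set $V$ and $p \in [0,1]$, let $V_p$ denote the random subset containing each element independently with probability $p$.

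\begin{theorem}\label{thm:random}
There is an absolute constant $C$ with the following property. Let $p \in (0,1]$, and let $D$ be a digraph on a set $V$ of $n \geq 2$ vertices with minimum out-degree $d \geq Cp^{-1}(\log n)^5$. Then there is a set $Z \subseteq V$ of size at least $d/(C\log n)$ such that, with probability at least $1-n^{-2}$, every ordered pair of distinct vertices of $Z$ is joined by a directed path whose internal vertices lie in $V_p$.
\end{theorem}

\subsubsection{Our methods: concentration and robust pairs}

Our starting point is the proof of the Bondy--Simonovits Theorem given by Frederickson and Yepremyan~\cite[Section~4]{FY}. They observe that walks in an out-regular digraph cannot spread out indefinitely, and they examine the first length at which the walks from some root concentrate on a small set. At that length, many endpoints are \emph{robustly} joined to the root, meaning that no intermediate vertex lies on a large share of the walks. Indeed, such intermediate vertices would reveal concentration at a shorter length. A related device for undirected graphs is the method of admissible paths of Conlon, Janzer, and Lee~\cite{CJL}. The feature of~\cite{FY} that matters here is that it uses out-degrees only.

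We use the same alternative: either walks keep spreading, or some pair is robustly joined. However, our paths cannot be short, since a blow-up of a directed cycle has out-degree $d$ and no directed cycle shorter than $n/d$. The ability to avoid a bounded set of vertices is then of little use. We instead call a pair robust if it is very likely to be joined through $V_p$, and we add all robust pairs to the digraph as new edges, repeating for as long as possible. The task becomes to find a complete subdigraph of the resulting digraph.

Several ingredients come from elsewhere. We pass from spread-out walks to paths in $V_p$ using the theorem of Frankston, Kahn, Narayanan, and Park~\cite{FKNP}. We locate the concentration by conditioning on a set that is as over-represented as possible, as in the work of Alweiss, Lovett, Wu, and Zhang~\cite{ALWZ}. Random vertex partitions are a standard tool when the out-degree is at least logarithmic~\cite{alon}, and Tomon~\cite{tomon} builds undirected subdivisions by linking through random sets. Our final step resembles the repeated removal of separators in~\cite{KOY}.

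\medskip
\noindent
\textbf{Notation.} Digraphs are finite and have no loops or parallel edges, but they may have antiparallel edges. Paths and walks are directed, and $\log$ is to base $2$. We write $N^+(u)$ and $N^-(u)$ for the out- and in-neighborhoods of $u$, and $\delta^+(D)$ for the minimum out-degree of $D$. For distinct vertices $u,z$ and a set $W$, we write $u \via{W} z$ if some path from $u$ to $z$ has all its internal vertices in $W$. It is equivalent to ask for such a walk. We use the convention $0^0=1$.

\medskip
\noindent
\textbf{Organization.} Section~\ref{sec:prelim} introduces the digraphs obtained by adding robust pairs. In Section~\ref{sec:reduction}, we reduce our results to one theorem about these digraphs and outline its proof. Section~\ref{sec:dense} contains the main argument, which finds a small dense subdigraph, and Section~\ref{sec:complete} extracts a complete subdigraph from it. Section~\ref{sec:remarks} lists some remaining questions.

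\section{Preliminaries}\label{sec:prelim}

A random subset $J$ of a finite set $V$ is \emph{$a$-spread} if $\PP(S \subseteq J) \leq a^{|S|}$ for every $S \subseteq V$. A family of subsets of $V$ is \emph{increasing} if it is closed under taking supersets. An increasing family that supports an $a$-spread distribution has fractional expectation-threshold at most $a$, so~\cite[Theorem~1.1]{FKNP} gives the following.

\begin{theorem}[Frankston, Kahn, Narayanan, Park~\cite{FKNP}]\label{thm:fknp}
There is an absolute constant $K \geq 1$ such that the following holds. Let $n \geq 2$, let $|V| \leq n$, and let $\mathcal F$ be an increasing family of subsets of $V$. If some $a$-spread random set always belongs to $\mathcal F$, then $\PP(V_r \in \mathcal F) \geq 1/2$ whenever $Ka\log n \leq r \leq 1$.
\end{theorem}

\subsection{Saturated digraphs}

Fix an integer $n \geq 2$ and a real number $p \in (0,1]$, and set
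\[m := \lfloor \log n \rfloor+1, \qquad r := \frac{p}{256m^2}.\]
Note that $2 \leq m \leq 2\log n$ and $n < 2^m$.

\begin{definition}
A digraph on a set $V$ of at most $n$ vertices is \emph{saturated} if it contains the edge $uz$ whenever $u \neq z$ and $\PP(u \via{V_p} z) \geq 1-n^{-4}$.
\end{definition}

With $n$ and $p$ fixed, every induced subdigraph of a saturated digraph is saturated. The next lemma shows that we can make a digraph saturated and still realize all the new edges in a single random set.

\begin{lemma}\label{lem:saturate}
Every digraph $D$ on a set $V$ of $n$ vertices is contained in a saturated digraph $D^*$ on $V$ with the following property. With probability at least $1-n^{-2}$, we have $u \via{V_p} z$ in $D$ for every $uz \in E(D^*)$.
\end{lemma}
\begin{proof}
Let $D_0 := D$. If $D_{i-1}$ is not saturated, choose a non-edge $u_iz_i$ such that $u_i \via{V_p} z_i$ holds in $D_{i-1}$ with probability at least $1-n^{-4}$, and add it to obtain $D_i$. After at most $n^2$ steps we reach a saturated digraph $D^*$.

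With probability at least $1-n^{-2}$, we have $u_i \via{V_p} z_i$ in $D_{i-1}$ for all $i$ simultaneously. On this event, we show by induction on $i$ that $u_i \via{V_p} z_i$ in $D$. Take a path from $u_i$ to $z_i$ in $D_{i-1}$ with internal vertices in $V_p$. By induction, each of its edges outside $D$ can be replaced by a path in $D$ with internal vertices in $V_p$. This gives the required walk in $D$.
\end{proof}

In a saturated digraph, a non-edge is unlikely to be joined through the sparser random set $V_r$.

\begin{lemma}\label{lem:nonedge}
If $u,z$ are distinct vertices of a saturated digraph and $uz$ is not an edge, then
\[\PP(u \via{V_r} z) \leq \frac{1}{64m}.\]
\end{lemma}
\begin{proof}
Suppose not. The union of $256m^2$ independent copies of $V_r$ is distributed as $V_{p'}$ for some $p' \leq p$. Hence $u \via{V_p} z$ fails with probability at most
\[\left(1-\frac1{64m}\right)^{256m^2} \leq e^{-4m} \leq n^{-4},\]
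so $uz$ is an edge, a contradiction.
\end{proof}

\section{From complete subdigraphs to subdivisions}\label{sec:reduction}

All our results are consequences of the following theorem, in which $K$ is the constant from Theorem~\ref{thm:fknp}.

\begin{theorem}\label{thm:saturated}
Let $d$ be an integer with $pd \geq 2^{14}Km^5$. Then every saturated digraph with minimum out-degree at least $d$ contains a complete digraph on at least $d/(128m)$ vertices.
\end{theorem}

We first carry out the deductions.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Take $C := 2^{19}K$. Since $m \leq 2\log n$, we have $pd \geq 2^{14}Km^5$. Let $D^*$ be given by Lemma~\ref{lem:saturate}. By Theorem~\ref{thm:saturated}, $D^*$ contains a complete digraph on a set $Z$ of size at least $d/(128m) \geq d/(C\log n)$. The conclusion of Lemma~\ref{lem:saturate} applies to all pairs in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
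Apply Theorem~\ref{thm:random} with $p := 1/h$, using the same constant $C$. The resulting set $Z$ satisfies $h \leq |Z| \leq n$, so we may choose distinct branch vertices for $H$ in $Z$.

Color the vertices of the host independently and uniformly with $h$ colors. Each color class is distributed as $V_p$. Since $hn^{-2}<1$, there is a coloring in which every class satisfies the conclusion of Theorem~\ref{thm:random}. At least $h-v(H) \geq e(H)$ classes contain no branch vertex. Assign a different such class to each edge of $H$, and join the corresponding branch vertices through that class. These paths form a subdivision of $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:s}]
The lower bound is Theorem~\ref{thm:main} with $H = \KK_t$ and $h=t^2$. For the upper bound, take two sets of size $d$ with all edges between them in both directions. Add $n-2d$ vertices of in-degree $0$, each sending edges to all of the first set. A subdivision of $\KK_t$ with $t \geq 2$ avoids the added vertices, and it has $k \geq t/2$ branch vertices in one of the two sets. Each of the $k(k-1)$ paths between these vertices has an internal vertex in the other set. Thus $k(k-1) \leq d$, which gives $t \leq 2\sqrt d+2$.
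\end{proof}

\subsection{Proof outline}

The main step towards Theorem~\ref{thm:saturated} is to find a set of fewer than $2d$ vertices inducing minimum out-degree $\Omega(d/m)$. Suppose there is none. After passing to a minimal subdigraph, every vertex has a plentiful supply of paths to vertices of out-degree less than $2d$.

Consider such a vertex $u$. Its out-neighborhood is small, so it contains no dense part. We deduce that many out-neighbors of $u$ lead into a set $X'$ which contains no out-neighbor of $u$, and inside which the out-degrees have dropped by only $O(d/m)$. By saturation, no vertex of $X'$ is robustly joined to $u$.

Now start a random walk at $u$, step to a random one of these out-neighbors, and continue inside $X'$. If the extra step does not make the walk more spread out, then the concentration is witnessed by a few vertices of $X'$, and one of these is robustly joined to $u$. This is impossible, so the extra step halves our bound on the probability of each endpoint. We can afford $m$ repetitions, after which every endpoint has probability less than $1/n$, a contradiction.

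\section{Finding a small dense set}\label{sec:dense}

For the rest of the proof, assume that $pd \geq 2^{14}Km^5$, and put
\[\theta := \frac{d}{2m}, \qquad q := \frac{16m}{d}.\]
The following inequalities are immediate:
\begin{equation}\label{eq:parameters}
\theta > 8, \qquad q \leq 1, \qquad r\theta \geq 4m, \qquad r \geq \frac{64Km^3}{d} = 4Kqm^2.
\end{equation}

\begin{definition}
A nonempty set $B$ of vertices of a digraph $D$ is \emph{dense} if $|B|<2d$ and $\delta^+(D[B]) \geq \theta/16$.
\end{definition}

Our aim is to show that every saturated digraph with minimum out-degree at least $d$ has a dense set. Passing to an induced subdigraph, it is enough to consider a saturated digraph $D$ with $\delta^+(D) \geq d$ in which no nonempty proper subset of $V := V(D)$ induces minimum out-degree at least $d$. We fix such a digraph throughout this section. Call a vertex \emph{low} if its out-degree is less than $2d$, and \emph{high} otherwise.

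\begin{lemma}\label{lem:order}
There is a low vertex. Moreover, the high vertices can be ordered so that each of them has at least $d$ out-neighbors that are low or earlier in the order.
\end{lemma}
\begin{proof}
Every nonempty set $A$ of high vertices contains a vertex with at least $d$ out-neighbors outside $A$. Otherwise $\delta^+(D[A]) \geq d+1$, and deleting any vertex of $A$ contradicts the minimality of $D$. In particular, $A \neq V$, so there is a low vertex. The order is obtained by applying this observation repeatedly to the set of high vertices not yet listed.
\end{proof}

Fix such an order. For each vertex $w$, choose a set $\Gamma(w)$ of exactly $d$ out-neighbors of $w$. If $w$ is high, we require them to be low or earlier than $w$.

\begin{definition}
A nonempty set $X \subseteq V$ is \emph{$b$-closed} if $|\Gamma(w) \setminus X| \leq b$ for every $w \in X$.
\end{definition}

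In particular, $V$ is $0$-closed. We next show that, inside a closed set, low vertices can be reached along well-spread paths.

\begin{lemma}\label{lem:descent}
Let $X$ be $(d/2)$-closed, and let $v \notin X$ satisfy $|\Gamma(v) \cap X| \geq d/2$. Then there is a random path $Q$ from $v$ to a low vertex of $X$ such that $V(Q) \setminus \{v\}$ is contained in $X$ and is $2q$-spread.
\end{lemma}
\begin{proof}
The probability that $V_q$ misses $\Gamma(w) \cap X$ for some $w \in X \cup \{v\}$ is at most $ne^{-qd/2} = ne^{-8m} \leq 1/2$. Condition on the event that this does not happen. Starting at $v$, repeatedly move from the current vertex $w$ to a vertex of $\Gamma(w) \cap X \cap V_q$, and stop on reaching a low vertex of $X$. The high vertices of $X$ that we visit strictly decrease in the order, so this produces a path $Q$. Since $V(Q) \setminus \{v\} \subseteq V_q$, a nonempty set $S$ is contained in $V(Q) \setminus \{v\}$ with conditional probability at most $2q^{|S|} \leq (2q)^{|S|}$.
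\end{proof}

The following lemma lets us leave the out-neighborhood of a low vertex for good, at a small cost in out-degree.

\begin{lemma}\label{lem:escape}
Suppose that $D$ has no dense set. Let $X$ be $b$-closed, where $b+\theta \leq d/2$, and let $u \in X$ be low. Then there are sets $X' \subseteq X$ and $T \subseteq N^+(u) \cap X$ satisfying:
\begin{enumerate}[label={\normalfont\textbf{A\arabic*}}]
\item\label{A:avoid} $X'$ contains neither $u$ nor any out-neighbor of $u$.
\item\label{A:closed} $X'$ is $(b+\theta)$-closed.
\item\label{A:T} $|T| \geq \theta/16$, and $|\Gamma(v) \cap X'| \geq d/2$ for every $v \in T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B := N^+(u) \cap X$, so that $d/2 \leq |B| < 2d$. No subset of $B$ is dense. We can therefore remove the vertices of $B$ one at a time, each having fewer than $\theta/16$ out-neighbors among those that remain. Let $T$ consist of the first $\lceil \theta/16 \rceil$ vertices removed. Then
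\begin{equation}\label{eq:few}
|N^+(v) \cap B| < \theta/8 \qquad \text{for every } v \in T.
\end{equation}

Choose a maximal sequence $w_1,\ldots,w_s$ of distinct vertices of $X \setminus B$ in which each $w_j$ has at least $\theta$ out-neighbors in $B \cup \{w_1,\ldots,w_{j-1}\}$. Define
\[F := \{w_1,\ldots,w_s\}, \qquad X' := X \setminus (B \cup F).\]
By maximality, every vertex of $X'$ has fewer than $\theta$ out-neighbors in $B \cup F$. Since $u$ has $|B| \geq \theta$ out-neighbors in $B$, it does not lie in $X'$, and~\ref{A:avoid} follows.

\begin{claim}\label{cla:T}
Every $v \in T$ has fewer than $\theta$ out-neighbors in $B \cup F$.
\end{claim}
\begin{subproof}
Suppose that $v \in T$ has at least $\theta$ out-neighbors in $B \cup F$. By~\eqref{eq:few}, at least $\theta/2$ of them lie in $F$. Call a vertex of $F$ an \emph{exit} if it has at least $\theta/2$ out-neighbors in $B$. Every vertex of $F$ that is not an exit has at least $\theta/2$ out-neighbors earlier in the sequence.

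We have just described at most $n$ sets of size at least $\theta/2$, one for $v$ and one for each non-exit. By~\eqref{eq:parameters}, the set $V_r$ meets all of them with probability at least $1-ne^{-r\theta/2} \geq 1-ne^{-2m} \geq 1/2$. When it does, we can walk from $v$ through $F \cap V_r$, moving to earlier and earlier vertices, until we arrive at an exit. Then $v \via{V_r} z$ for at least $\theta/2-1$ vertices $z \in B \setminus \{v\}$. Consequently,
\[\sum_{z \in B \setminus \{v\}} \PP(v \via{V_r} z) \geq \frac\theta4-\frac12.\]
On the other hand, by~\eqref{eq:few} and Lemma~\ref{lem:nonedge}, this sum is at most
\[\frac\theta8+\frac{2d}{64m} = \frac{3\theta}{16}.\]
These bounds are incompatible because $\theta>8$.
\end{subproof}

Thus every $w \in X' \cup T$ has fewer than $\theta$ out-neighbors in $B \cup F$, and so $|\Gamma(w) \setminus X'| \leq b+\theta \leq d/2$. This gives~\ref{A:T}. In particular, $X'$ is nonempty, so it also gives~\ref{A:closed}.
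\end{proof}

We come now to the main lemma. For a walk $\Pi = (x_0,\ldots,x_\ell)$ with $\ell \geq 0$, write
\[\last(\Pi) := x_\ell, \qquad I(\Pi) := \{x_j : 0<j<\ell\}.\]
Below, a \emph{random walk} is any random variable whose values are walks; no Markov property is assumed.

\begin{lemma}\label{lem:dense}
The digraph $D$ has a dense set.
\end{lemma}
\begin{proof}
Suppose otherwise.

\begin{claim}\label{cla:spread}
Let $0 \leq i \leq m$, let $X$ be $((m-i)\theta)$-closed, and let $u \in X$ be low. Then there is a random walk $\Pi$ in $D[X]$ starting at $u$ such that
\begin{equation}\label{eq:spread}
\PP\big(\last(\Pi)=z,\ S \subseteq I(\Pi)\big) \leq 2^{-i}(4qi)^{|S|} \qquad \text{for all } z \in V \text{ and } S \subseteq V.
\end{equation}
\end{claim}
\begin{subproof}
We use induction on $i$. For $i=0$, take the walk of length zero. Suppose that the claim holds for some $i<m$, and let $X$ be $((m-i-1)\theta)$-closed with $u \in X$ low. Since $m\theta = d/2$, Lemma~\ref{lem:escape} applies and gives sets $T$ and $X'$, where $X'$ is $((m-i)\theta)$-closed. Note that $T \cap X' = \emptyset$ by~\ref{A:avoid}. We generate $\Pi$ as follows.
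\begin{enumerate}
\item Choose $v \in T$ uniformly at random, and move from $u$ to $v$.
\item Given $v$, follow the random path $Q$ from Lemma~\ref{lem:descent} to a low vertex $u' \in X'$.
\item Given $v$ and $Q$, follow the random walk $\Pi'$ that the inductive hypothesis provides for $X'$ and $u'$.
\end{enumerate}
All vertices of $\Pi$ after $v$ lie in $X'$, and $I(\Pi) \subseteq V(Q) \cup I(\Pi')$.

Put $a := 4q(i+1)$. For $S \subseteq X'$, summing over the possible subsets $S_1 \subseteq S$ covered by $Q$ gives
\begin{align}
\PP\big(\last(\Pi)=z,\ S \subseteq I(\Pi) \mid v\big)
&\leq \sum_{S_1 \subseteq S} (2q)^{|S_1|} \cdot 2^{-i}(4qi)^{|S \setminus S_1|} \nonumber\\
&= 2^{-i}(a-2q)^{|S|} \nonumber\\
&\leq 2^{-i}a^{|S|}\left(1-\frac1{2m}\right)^{|S|}. \label{eq:given v}
\end{align}

Now choose $z \in V$ and $S \subseteq V$ to maximize
\[\lambda := a^{-|S|}\,\PP\big(\last(\Pi)=z,\ S \subseteq I(\Pi)\big).\]
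We must show that $\lambda \leq 2^{-i-1}$, so assume that $\lambda > 2^{-i-1}$. Then $z \in X'$ and $S \subseteq T \cup X'$, and $S$ has at most one vertex in $T$.

Suppose first that $S$ contains a vertex of $T$. This vertex is chosen in Step~1 with probability $1/|T|$. Applying~\eqref{eq:given v} to the rest of $S$, we obtain
\[\lambda \leq \frac{2^{-i}}{a|T|} \leq 2^{-i-1},\]
because $a|T| \geq 4q\theta/16 = 2$. This is a contradiction, so $S \subseteq X'$.

Averaging~\eqref{eq:given v} over $v$ now gives $2^{-i-1} < \lambda \leq 2^{-i}e^{-|S|/(2m)}$. Hence $|S| < 2m\ln 2$, and the set $Y := S \cup \{z\} \subseteq X'$ has size at most $2m$.

Condition on the event $\mathcal E$ that $\last(\Pi)=z$ and $S \subseteq I(\Pi)$, and let $J := I(\Pi) \setminus S$. For every $S' \subseteq V \setminus S$, the maximality of $\lambda$ yields
\[\PP(S' \subseteq J \mid \mathcal E) = \frac{\PP\big(\last(\Pi)=z,\ S \cup S' \subseteq I(\Pi)\big)}{\lambda a^{|S|}} \leq a^{|S'|}.\]
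So $J$ is $a$-spread under this conditioning. Following $\Pi$ until its first visit to $Y$ shows that $J$ always belongs to the increasing family
\[\mathcal F := \{W \subseteq V : u \via{W} y \text{ for some } y \in Y\}.\]
By~\eqref{eq:parameters}, we have $Ka\log n \leq 4Kqm^2 \leq r$. Theorem~\ref{thm:fknp} therefore gives $\PP(V_r \in \mathcal F) \geq 1/2$. However, $Y$ contains neither $u$ nor any out-neighbor of $u$ by~\ref{A:avoid}, so Lemma~\ref{lem:nonedge} gives
\[\PP(V_r \in \mathcal F) \leq \frac{|Y|}{64m} \leq \frac1{32}.\]
This contradiction completes the induction.
\end{subproof}

Apply Claim~\ref{cla:spread} with $i=m$, $X=V$, and any low vertex $u$. Taking $S=\emptyset$ in~\eqref{eq:spread}, we find that each vertex is the end of $\Pi$ with probability at most $2^{-m}<1/n$. This is impossible, since $|V| \leq n$.
\end{proof}

\section{Complete subdigraphs}\label{sec:complete}

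It remains to turn a dense set into a complete subdigraph. The point is that, in a saturated digraph, deleting an entire in-neighborhood has little effect on the out-degrees of the other vertices.

\begin{lemma}\label{lem:delete}
Let $w,z$ be distinct vertices of a saturated digraph. If $wz$ is not an edge, then $w$ has fewer than $4m/p$ out-neighbors in $N^-(z)$.
\end{lemma}
\begin{proof}
Otherwise $V_p$ meets $N^+(w) \cap N^-(z)$ with probability at least $1-e^{-4m} \geq 1-n^{-4}$. Whenever it does, we have $w \via{V_p} z$. Saturation then forces $wz$ to be an edge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saturated}]
Let $D$ be saturated with $\delta^+(D) \geq d$. Applying Lemma~\ref{lem:dense} to a minimal induced subdigraph with this property, we obtain a set $B$ with
\[|B|<2d \qquad \text{and} \qquad \delta^+(D[B]) \geq \delta := \frac{d}{32m}.\]
Call $z \in B$ \emph{popular} if it has at least $\delta/4$ in-neighbors in the current set $B$. As long as there is a popular vertex $z$ with $B \not\subseteq N^-(z) \cup \{z\}$, replace $B$ by $B \setminus (N^-(z) \cup \{z\})$.

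The set $B$ remains nonempty. Each step removes at least $\delta/4$ vertices, so there are at most $8d/\delta = 256m$ steps. A vertex that survives a step sends no edge to $z$, so by Lemma~\ref{lem:delete} it loses fewer than $4m/p$ out-neighbors in that step. Its total loss is therefore at most
\[\frac{2^{10}m^2}{p} \leq \frac{d}{16m^3} \leq \frac\delta2,\]
where we used $pd \geq 2^{14}m^5$ and $m \geq 2$.

When the process stops, $D[B]$ thus has at least $|B|\delta/2$ edges. Let $Z$ be the set of popular vertices at that time. At most $|B|\delta/4$ of these edges end outside $Z$, and at most $|B||Z|$ end in $Z$. Hence $|Z| \geq \delta/4 = d/(128m)$. Since the process has stopped, each vertex of $Z$ receives an edge from every other vertex of $B$. In particular, $D[Z]$ is complete.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{The power of the logarithm}

We have not tried to optimize the exponent $5$ in Theorem~\ref{thm:main}. Our argument removes an out-neighborhood about $\log n$ times, and each removal costs at least about $\log n$ in out-degree, so a new idea seems necessary to go below $(\log n)^2$. Thomassen's construction may well be of the right order.

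\begin{question}
For each $t$, is there a constant $C_t$ such that every $n$-vertex digraph with minimum out-degree at least $C_t\log n$ contains a subdivision of $\KK_t$?
\end{question}

\subsection{Polynomial out-degree}

When $d$ is linear in $n$ and $d \leq n/2$, Theorem~\ref{thm:koy} gives $s(n,d) = \Theta(\sqrt d)$, which is sharper than Corollary~\ref{cor:s}. It would be interesting to know how far this extends.

\begin{question}
Is it true that, for every fixed $\varepsilon>0$, we have $s(n,d) = \Theta(\sqrt d)$ whenever $n^\varepsilon \leq d \leq n/2$?
\end{question}

\subsection{Mader's conjecture}

Theorem~\ref{thm:main} restricts the possible counterexamples to Conjecture~\ref{conj:mader}. For fixed $t$, a digraph with minimum out-degree $d$ and no subdivision of the transitive tournament on $t$ vertices must have at least $2^{\Omega(d^{1/5})}$ vertices. Our proof makes no use of the acyclicity of the pattern, and Theorem~\ref{thm:thomassen} shows that a proof of the full conjecture would have to.

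\end{document}
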